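# The exact complexity of isomorphism for oligomorphic groups, monoids and clones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that topological isomorphism of closed oligomorphic groups, equivalently bi-interpretability of ω-categorical structures, is Borel bireducible with the universal countable Borel equivalence relation. It was open whether this relation is smooth. The same holds for endomorphism monoids and polymorphism clones of ω-categorical structures, and it holds already for structures with one ternary relation. We also prove that the outer automorphism groups of closed oligomorphic groups are exactly the totally disconnected locally compact Polish groups. For structures of finite signature they are exactly the countable groups.

## 1. Introduction

A countable structure $\mathbb A$ is ω-categorical if and only if $\operatorname{Aut}(\mathbb A)$ is *oligomorphic*, that is, has finitely many orbits on $n$-tuples for every $n$. The automorphism group $\operatorname{Aut}(\mathbb A)$, the endomorphism monoid $\operatorname{End}(\mathbb A)$ and the polymorphism clone $\operatorname{Pol}(\mathbb A)$ carry the topology of pointwise convergence. For such objects, $\cong$ always means topological isomorphism.

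Bodirsky and Schneider [BS] characterised the topological monoids and clones that arise from ω-categorical structures. We determine how hard it is to classify them. This problem has a model-theoretic meaning, by two theorems about ω-categorical structures:

* $\operatorname{Aut}(\mathbb A)\cong\operatorname{Aut}(\mathbb B)$ if and only if $\mathbb A$ and $\mathbb B$ are bi-interpretable (Coquand; see [AZ]).
* $\operatorname{Pol}(\mathbb A)\cong\operatorname{Pol}(\mathbb B)$ if and only if they are bi-interpretable by primitive positive (pp) formulas (Bodirsky and Pinsker [BP]).

Let $\mathcal X$ be the standard Borel space of ω-categorical structures on $\omega$, in a relational signature with countably infinitely many symbols of each arity. Smaller signatures are included by making the unused relations empty. Write $\cong_{\rm Aut}$, $\cong_{\rm End}$ and $\cong_{\rm Pol}$ for the three resulting equivalence relations on $\mathcal X$.

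An equivalence relation is *smooth* if it is Borel reducible to equality on $\mathbb R$. Let $E_\infty$ be the orbit equivalence relation of the shift action of the free group $F_2$ on $2^{F_2}$. Every Borel equivalence relation with countable classes is Borel reducible to $E_\infty$ [DJK]. In particular, $E_\infty$ is not smooth.

### Previous results

Kechris, Nies and Tent [KNT] began the study of the complexity of $\cong_{\rm Aut}$ and reduced it to graph isomorphism. Nies, Schlicht and Tent [NST] improved the upper bound to $E_\infty$. They asked whether there is any lower bound beyond equality on $\mathbb R$, and suggested that there might be none for finite signatures.

Later work proved smoothness on subclasses:

* Paolini [Pa] treated structures with weak elimination of imaginaries.
* Nies and Paolini [NP] treated groups without algebraicity, and groups with finitely many essential subgroups up to conjugacy.
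* Feller and Pinsker [FP] proved that $\cong_{\rm Pol}$ is smooth on transitive model-complete cores without algebraicity.

Nies and Paolini also suggested that a proof of non-smoothness would need groups that are not *$\mathfrak G$-finite*. Here $\mathfrak G$-finite means that every open subgroup has a least open subgroup of finite index.

A related invariant is $\operatorname{Out}(G)=\operatorname{Aut}(G)/\operatorname{Inn}(G)$. The group $\operatorname{Aut}(G)$ consists of the topological automorphisms of $G$, with the topology of pointwise convergence on cosets of open subgroups. For closed oligomorphic $G$, Nies and Paolini [NP] proved that $\operatorname{Out}(G)$ is a totally disconnected locally compact (t.d.l.c.) Polish group. They asked whether it is always profinite. Every separable profinite group was known to occur [Ni, §6]. For structures of finite signature, $\operatorname{Out}(G)$ was known to be countable, and Nies asked whether it is always finite [B+, Problem 2.1].

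### New results

A *partial Steiner triple system* is a set with a family of 3-element subsets, any two of which share at most one point. We regard it as a structure with one symmetric ternary relation.

**Theorem A.** *Each of $\cong_{\rm Aut}$, $\cong_{\rm End}$ and $\cong_{\rm Pol}$ is Borel bireducible with $E_\infty$.*

*Moreover, there is a continuous map $x\mapsto\mathbb A_x$ from $2^{F_2}$ to ω-categorical partial Steiner triple systems that reduces $E_\infty$ to all three relations at once. Each $\operatorname{Aut}(\mathbb A_x)$ is transitive and $\mathfrak G$-finite, and every first-order definable relation of $\mathbb A_x$ is pp-definable.*

Thus classifying ω-categorical structures up to bi-interpretability is exactly as hard as classifying finitely generated groups up to isomorphism [TV]. Finite relatedness, the property singled out at the end of [BS], does not make the problem easier. The $\mathbb A_x$ are transitive model-complete cores, so the assumption of no algebraicity in [FP] cannot be dropped.

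**Theorem B.** *Let $L$ be a topological group.*

1. *$L\cong\operatorname{Out}(G)$ for some closed oligomorphic group $G$ if and only if $L$ is a t.d.l.c. Polish group.*
2. *$L\cong\operatorname{Out}(\operatorname{Aut}(\mathbb A))$ for some ω-categorical $\mathbb A$ of finite signature if and only if $L$ is countable and discrete. In that case $\mathbb A$ can be chosen to be a partial Steiner triple system.*

The upper bound for $\cong_{\rm Aut}$ and the "only if" parts of Theorem B are the known results quoted above. The remaining assertions are new, and they settle the questions just listed.

### Method

We build a hypergraph with infinitely many sorts. Each sort on its own is ω-categorical and interprets all the others. The topological group determines the whole system of sorts, but does not single out one of them. The symmetries of the system of sorts therefore become the outer automorphisms, and we can prescribe them.

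The construction is a many-sorted version of Hrushovski's ω-categorical predimension construction (see [EHN] for an account). Proposition 3.3 is an analogue of weak elimination of imaginaries for free amalgamation (compare [MT, Co]), and we use it to recover closed sets from the group in the manner of [Pa]. Section 5 adapts the idea of Hrushovski's encoding into a finite signature (see [Ho, §7.4]), carrying it out inside all sorts simultaneously. We prove everything we need about these constructions.

## 2. Generic hypergraphs

### Predimension

A hypergraph is a set of points with a family of nonempty finite subsets, called edges. Subsets carry the induced hypergraph. For a finite set $X$ of points put
$$\delta(X)=|X|-\#\{\text{edges contained in }X\}.$$
Then
$$\delta(X\cup Y)\le\delta(X)+\delta(Y)-\delta(X\cap Y),\tag{1}$$
with equality if and only if every edge in $X\cup Y$ lies in $X$ or in $Y$.

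A finite set $A\subseteq B$ is *closed* in $B$, written $A\le B$, if $\delta(X)>\delta(A)$ for all finite $X$ with $A\subsetneq X\subseteq B$.

A finite hypergraph $B=B_1\cup B_2$ is the *free amalgam* of $B_1$ and $B_2$ over $A=B_1\cap B_2$ if $A\le B_1$, $A\le B_2$, and every edge of $B$ lies in $B_1$ or in $B_2$.

**Lemma 2.1.** *Let $B$ be a finite hypergraph.*

*(a) If $A\le B$ and $X\subseteq B$, then $A\cap X\le X$.*

*(b) The relation $\le$ is transitive, and intersections of closed sets are closed. Hence every $X\subseteq B$ has a least closed superset $\operatorname{cl}(X)$. It can be computed inside any closed set containing $X$.*

*(c) The number $d(X):=\delta(\operatorname{cl}X)$ equals $\min\{\delta(Y):X\subseteq Y\subseteq B\}$.*

*(d) If $B$ is the free amalgam of $B_1,B_2$ over $A$, and $A\subseteq B_1'\le B_1$, then $B_1'\cup B_2\le B$. In particular, $B_2\le B$.*

*Proof.* (a) If $A\cap X\subsetneq Y\subseteq X$, then (1) gives $\delta(Y)-\delta(A\cap X)\ge\delta(A\cup Y)-\delta(A)>0$.

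(b) Let $A\le A'\le B$ and $A\subsetneq X$. By (a), $\delta(X)\ge\delta(X\cap A')\ge\delta(A)$, and at least one inequality is strict. For any closed $A,A'$ we have $A\cap A'\le A'\le B$ by (a).

(c) Among the supersets of $X$ with least $\delta$, take a maximal one $Y$. It is closed, so it contains $\operatorname{cl}X$. If the containment were proper, then $\delta(Y)>\delta(\operatorname{cl}X)$, a contradiction.

(d) For $X\supseteq B_1'\cup B_2$ we have $\delta(X)=\delta(X\cap B_1)+\delta(B_2)-\delta(A)$. Now use $B_1'\le B_1$. ∎

### Schemes and admissible classes

A *scheme* is a nonempty countable set $I$ with integers $c(i,j)\ge3$, given for distinct $i,j\in I$, such that
$$\{j\ne i:\min(c(i,j),c(j,i))\le n\}\ \text{ is finite for all } i \text{ and } n.\tag{2}$$
An isomorphism of schemes is a bijection preserving $c$. We topologise $\operatorname{Aut}(I,c)$ as a closed subgroup of $\operatorname{Sym}(I)$.

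In an *$I$-sorted* hypergraph every point has a sort in $I$. Isomorphisms and embeddings preserve sorts unless we say otherwise. Let $\mathcal C(I,c)$ be the class of finite $I$-sorted hypergraphs satisfying the following conditions.

* **(C0)** Every edge is either a *line*, consisting of three points of the same sort, or an *$(i,j)$-edge* for some $i\ne j$, consisting of $c(i,j)$ points of sort $i$ and one point of sort $j$.
* **(C1)** The empty set, all singletons and all edges are closed. No edge properly contains another.
* **(C2)** $|X|\le22^{\delta(X)}$ for every subset $X$.

A line with two points in a closed set is contained in that set, because adding its third point does not increase $\delta$. Since lines are closed, two distinct points lie on at most one line.

Call a class $\mathcal K\subseteq\mathcal C(I,c)$ *admissible* if it is closed under isomorphisms, closed subsets and free amalgams, and contains every hypergraph that consists of a single edge as in (C0).

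**Lemma 2.2.** *The class $\mathcal C(I,c)$ is admissible.*

*Proof.* Only free amalgams need an argument. Let $B$ be the free amalgam of $B_1,B_2\in\mathcal C(I,c)$ over $A$. Condition (C0) is clear, and (C1) follows from Lemma 2.1(b),(d).

For (C2), let $X$ be contained in neither $B_1$ nor $B_2$, and put $X_k=X\cap B_k$. By Lemma 2.1(a), $\delta(X_k)>\delta(X\cap A)$ for $k=1,2$. Hence
$$\delta(X)=\delta(X_1)+\delta(X_2)-\delta(X\cap A)\ge\delta(X_k)+1\qquad(k=1,2).$$
So $|X|\le|X_1|+|X_2|\le2\cdot22^{\delta(X)-1}$. ∎

### The generic hypergraph

An admissible class $\mathcal K$ has a *generic hypergraph* $M$. This is the union of a chain $M^0\le M^1\le\cdots$ in $\mathcal K$ with the following extension property.

> If $A\le M$ and $A\le B\in\mathcal K$, then $B$ embeds over $A$ onto a closed subset of $M$.

To build $M$, list with infinite repetition all pairs $(A,B)$ in which $B$ is a finite $I$-sorted hypergraph on a subset of $\omega$ and $A\subseteq B$. Start with $M^0=\varnothing$. At step $n$, test whether the $n$th pair satisfies $A\le B\in\mathcal K$ and $A\le M^n$, with the same induced structure on $A$. If so, freely amalgamate a copy of $B$ with $M^n$ over $A$, using the least unused natural numbers as new points. Otherwise put $M^{n+1}=M^n$.

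By back-and-forth, every isomorphism between closed subsets of two generic hypergraphs for $\mathcal K$ extends to an isomorphism between them. Thus $M$ is unique up to isomorphism. It is also *homogeneous*: isomorphisms between its closed subsets extend to automorphisms. Closed sets are finite by definition, and every finite subset of $M$ has a closure.

Until the end of Section 3, fix such an $M$ and let $G=\operatorname{Aut}(M)$. Let $M_i$ be the set of points of sort $i$, and let $G_X$ be the pointwise stabiliser of $X$. Since singletons are closed, the orbits of $G$ on $M$ are the sets $M_i$. They are infinite, by free amalgamation over $\varnothing$.

**Proposition 2.3.** *For every $i\in I$, restriction to $M_i$ is a topological isomorphism from $G$ onto a closed transitive oligomorphic subgroup of $\operatorname{Sym}(M_i)$.*

*Proof.* Let $y\in M_j$ with $j\ne i$. There is an $(i,j)$-edge in $M$, so by transitivity there is one, say $e$, containing $y$. Put $X=e\setminus\{y\}\subseteq M_i$. Since $\delta(X)=\delta(e)$ and $e$ is closed, we have $\operatorname{cl}X=e$. Therefore $G_X$ fixes $y$.

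It follows that restriction is injective and is a homeomorphism onto its image. The image is a Polish subgroup of $\operatorname{Sym}(M_i)$, and so it is closed.

Now let $\bar a\in M_i^n$ and $B=\operatorname{cl}(\bar a)$. By Lemma 2.1(c) and (C2), $|B|\le22^n$. Every connected component of $B$ meets $\bar a$. Indeed, a component has positive $\delta$ because $\varnothing$ is closed, so deleting one that misses $\bar a$ would contradict Lemma 2.1(c).

Join distinct $j,k\in I$ when $\min(c(j,k),c(k,j))\le22^n$. By (2) this graph is locally finite, and every sort occurring in $B$ is within distance $22^n$ of $i$. So there are finitely many possibilities for $(B,\bar a)$ up to isomorphism. By homogeneity, $G$ has finitely many orbits on $M_i^n$. ∎

## 3. Recovering the scheme from the group

For closed $B,D\subseteq M$, write $B\perp_C D$ if $B\cap D=C$, the set $B\cup D$ is closed, and every edge in $B\cup D$ lies in $B$ or in $D$. This relation is symmetric in $B$ and $D$, and it is $G$-invariant.

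**Lemma 3.1.** *Let $B,C,D$ be closed, with $C\subseteq B\cap D$.*

*(a) There is $g\in G_C$ with $gB\perp_C D$.*

*(b) If $B\perp_C D$ and $C\subseteq B'\le B$, then $B'\perp_C D$.*

*(c) If $g\in G_C$, $B\perp_C D$ and $gB\perp_C D$, then some element of $G_D$ agrees with $g$ on $B$.*

*(d) Every point outside $C$ has an infinite $G_C$-orbit.*

*Proof.* For (a), embed the free amalgam over $C$ of $D$ and a copy of $B$ onto a closed subset of $M$, fixing $D$. Then use homogeneity. Part (b) is Lemma 2.1(d). For (c), the map $g|_B\cup\mathrm{id}_D$ is an isomorphism between closed sets. For (d), part (a) shows that $G_C$ can move a point outside $C$ out of any given finite set. ∎

**Lemma 3.2.** *If $A$ and $B$ are closed, then $\langle G_A,G_B\rangle=G_{A\cap B}$.*

*Proof.* Put $H=\langle G_A,G_B\rangle$, $C=A\cap B$ and $E=\operatorname{cl}(A\cup B)$. Clearly $H\subseteq G_C$.

*Claim. For every closed $D\supseteq C$ there is $h\in H$ with $hD\perp_C E$.*

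The integers $d(hD\cup E)$ are bounded by $|D|+|E|$. Choose $h\in H$ to maximise $d(hD\cup E)$ and, subject to that, to minimise $|\operatorname{cl}(hD\cup E)|$. Replace $D$ by $hD$.

Let $F=\operatorname{cl}(D\cup A)$, and take $g\in G_A$ with $gF\perp_A E$. Then $\operatorname{cl}(gD\cup E)=gF\cup E$. Using maximality, Lemma 2.1(c), inequality (1) and closedness of $A$, in that order, we obtain
$$
\begin{aligned}
\delta(F)+\delta(E)-\delta(A)=d(gD\cup E)&\le d(D\cup E)\\
&\le\delta(F\cup E)\\
&\le\delta(F)+\delta(E)-\delta(F\cap E)\\
&\le\delta(F)+\delta(E)-\delta(A).
\end{aligned}
$$
So equality holds throughout. Hence $F\cap E=A$, and every edge in $F\cup E$ lies in $F$ or in $E$. Also $gD$ attains the maximum, so minimality gives
$$|\operatorname{cl}(D\cup E)|\le|gF\cup E|=|F\cup E|.$$
Since $F\cup E\subseteq\operatorname{cl}(D\cup E)$, these two sets are equal.

Put $P=\operatorname{cl}(D\cup E)\setminus E$. We have shown that $\operatorname{cl}(D\cup A)=P\cup A$, and that every edge of $P\cup E$ meeting $P$ lies in $P\cup A$. The same argument applies with $B$ in place of $A$. Intersecting, we find that $P\cup C$ is closed, contains $D$, and contains every edge of $P\cup E$ that meets $P$. Thus $(P\cup C)\perp_C E$. The claim follows from Lemma 3.1(b).

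Now let $g\in G_C$. Apply the claim to $D=\operatorname{cl}(E\cup gE)$ and put $E'=h^{-1}E$. Then $D\perp_C E'$, so $E\perp_C E'$ and $gE\perp_C E'$. By Lemma 3.1(c), some $u\in G_{E'}$ agrees with $g$ on $E$. We have $u\in h^{-1}G_Eh\subseteq H$ and $u^{-1}g\in G_E\subseteq H$. Hence $g\in H$. ∎

**Proposition 3.3.** *Every open subgroup of $G$ contains $G_A$ with finite index, for some closed $A$. The map $A\mapsto G_A$ is an anti-isomorphism from the poset of closed sets onto the poset of open subgroups that have no proper open subgroup of finite index. In particular, $G$ is $\mathfrak G$-finite.*

*Proof.* Let $H$ be open, and choose a closed set $A$ of least size with $G_A\subseteq H$. For $h\in H$ we have $G_{hA}=hG_Ah^{-1}\subseteq H$. Lemma 3.2 gives $G_{A\cap hA}\subseteq H$, so $hA=A$. Thus $H$ permutes $A$, and $G_A$ has finite index in $H$.

Next let $A$ be any closed set, and let $K$ be an open subgroup of finite index in $G_A$. Choose a closed $B$ such that $G_B$ has finite index in $K$. Every point of $B$ then has a finite $G_A$-orbit. By Lemma 3.1(d), $B\subseteq A$, so $K=G_A$.

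Finally, Lemma 3.1(d) shows that $G_A\subseteq G_B$ if and only if $B\subseteq A$, for closed $A$ and $B$. The assertions follow. ∎

**Theorem 3.4.** *Let $M,M'$ be generic for admissible classes $\mathcal K,\mathcal K'$ over schemes $(I,c),(I',c')$. Let $G,G'$ be their automorphism groups.*

*(a) Every topological isomorphism $\Phi:G\to G'$ is conjugation by a unique bijection $\pi:M\to M'$. This bijection carries the edges of $M$ onto those of $M'$. There is an isomorphism of schemes $\sigma$ with $\pi(M_i)=M'_{\sigma(i)}$ for all $i$.*

*(b) If relabelling sorts by an isomorphism of schemes $\sigma$ carries $\mathcal K$ onto $\mathcal K'$, then $\sigma$ arises in this way from some $\Phi$.*

*(c) If $\mathcal K$ is invariant under $\operatorname{Aut}(I,c)$, then $\operatorname{Out}(G)\cong\operatorname{Aut}(I,c)$.*

*Proof.* (a) By Proposition 3.3, $\Phi$ induces an isomorphism between the posets of closed sets. Their atoms are the singletons. So the equation $\Phi(G_a)=G'_{\pi(a)}$ defines a bijection $\pi$, which carries the closed sets of $M$ onto those of $M'$. From $G_{ga}=gG_ag^{-1}$ we get $\pi(ga)=\Phi(g)\pi(a)$. Thus $\Phi$ is conjugation by $\pi$. Any bijection inducing $\Phi$ satisfies the equation defining $\pi$, which gives uniqueness.

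The edges are exactly the minimal closed sets that have a non-closed subset. Indeed, an edge is closed, and deleting one of its points leaves a non-closed set. All subsets of a closed set containing no edge are closed. Finally, no edge properly contains another. Hence $\pi$ carries edges onto edges.

Since $\pi$ maps orbits to orbits, it induces a bijection $\sigma:I\to I'$. It maps an $(i,j)$-edge to an edge with $c(i,j)\ge3$ points of sort $\sigma(i)$ and one point of sort $\sigma(j)$. So $c'(\sigma(i),\sigma(j))=c(i,j)$.

(b) After relabelling by $\sigma$, the hypergraph $M$ is generic for $\mathcal K'$. It is therefore isomorphic to $M'$.

(c) Let $N$ be the group of permutations of $M$ that preserve the set of edges and the partition into sorts. It is closed in $\operatorname{Sym}(M)$, so it is Polish. By (a), conjugation is a group isomorphism $N\to\operatorname{Aut}(G)$, and it carries $G$ onto $\operatorname{Inn}(G)$.

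This isomorphism is a homeomorphism. By Proposition 3.3, each open coset is a finite union of cosets $gG_A$. Conjugation by $\pi$ preserves $gG_A$ whenever $\pi$ fixes $A\cup gA$ pointwise. Conversely, if conjugation by $\pi$ preserves $G_a$, then $\pi(a)=a$.

The action on sorts is a continuous homomorphism $N\to\operatorname{Aut}(I,c)$ with kernel $G$. It is onto by (b). The open mapping theorem for Polish groups gives $N/G\cong\operatorname{Aut}(I,c)$. ∎

## 4. Proof of Theorem B(1)

Necessity is [NP, Theorem 1.1]. For sufficiency, let $L$ be a t.d.l.c. Polish group. By Proposition 2.3 and Theorem 3.4(c), applied to the full class $\mathcal C(I,c)$, it is enough to find a scheme with $\operatorname{Aut}(I,c)\cong L$.

By van Dantzig's theorem, the identity of $L$ has a neighbourhood basis $U_0\supseteq U_1\supseteq\cdots$ of compact open subgroups. Let
$$I=\bigsqcup_{n\in\omega}L/U_n,$$
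and let $o_n$ be the trivial coset in the $n$th summand. The point stabilisers of $L$ on $I$ are compact and open, and include all the $U_n$. Hence $L\to\operatorname{Sym}(I)$ is a topological embedding.

Label the $L$-orbits on ordered pairs of distinct points by distinct integers $\ge3$. Let $c(i,j)$ be the label of the orbit of $(i,j)$. Compact stabilisers have finite orbits on $I$, so (2) holds. Clearly $L\subseteq\operatorname{Aut}(I,c)$.

Let $\sigma\in\operatorname{Aut}(I,c)$, and put $K_n=\{g\in L:go_n=\sigma o_n\}$. For each $n$, some $g\in L$ agrees with $\sigma$ on $(o_n,o_{n+1})$. For this $g$ we have $K_{n+1}=gU_{n+1}\subseteq gU_n=K_n$. By compactness there is $g\in\bigcap_nK_n$. Then $\tau=g^{-1}\sigma$ fixes every $o_n$.

Given any other $y\in I$, choose $n$ such that $U_n$ fixes $y$. The pairs $(o_n,y)$ and $(o_n,\tau y)$ lie in the same $L$-orbit, so $\tau y\in U_ny=\{y\}$. Hence $\sigma=g\in L$. ∎

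## 5. Reduction to one ternary relation

Fix a countable group $\Lambda$ and an injection $\nu:\Lambda\to\omega$. The group acts on $2^\Lambda$ by $(\lambda x)(g)=x(\lambda^{-1}g)$. For $x\in2^\Lambda$, define a scheme on $\Lambda$ by
$$c_x(g,h)=3+2\nu(g^{-1}h)+x(g).$$
The value $c_x(g,h)$ determines both $g^{-1}h$ and $x(g)$. Consequently,
$$\text{the isomorphisms }(\Lambda,c_x)\to(\Lambda,c_y)\text{ are the left translations by those }\lambda\text{ with }\lambda x=y.\tag{3}$$
When $\Lambda$ is trivial, we consider only $x=y=0$.

We shall define admissible classes $\mathcal K_x\subseteq\mathcal C(\Lambda,c_x)$ for which the lines within one sort define the entire structure. For a $\Lambda$-sorted hypergraph $B$, write $\lambda B$ for the result of multiplying all sorts on the left by $\lambda$.

### Gadgets

A *condition of arity $r\ge1$* is a finite nonempty set $T$ of isomorphism types of pairs $(B,\bar b)$. Here $B$ is a finite $\Lambda$-sorted hypergraph, and $\bar b$ is an $r$-tuple of distinct points of sort $1\in\Lambda$.

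There are countably many conditions. Assign to them pairwise distinct integers $\ell(T)$, with $\ell(T)\ge2r+2$ when $T$ has arity $r$. This assignment does not depend on $x$.

Let $T$ have arity $r$, and put $\ell=\ell(T)$. The *gadget* $\Gamma_T$ is the partial Steiner triple system with the following points and lines.

* Its *core* is $W_T=\{u_s,v_s:s\in\mathbb Z/\ell\}\cup\{p,p',q,q'\}$.
* Its *marker lines* are $\{u_s,v_s,u_{s+1}\}$ for $s\in\mathbb Z/\ell$, together with $\{u_0,p,p'\}$ and $\{v_0,q,q'\}$.
* For $1\le t\le r$ there is a further point $z_t$ and a *terminal line* $\{z_t,v_{2t-1},v_{2t}\}$.
* For each pair of core points not yet on a common line, there is a new *private point*, which forms a *private line* with that pair.

Thus any two core points are collinear, and every other point lies on a line with two core points. The incidence graph of the core points and marker lines has exactly one cycle, of length $2\ell\ge8$.

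**Lemma 5.1.** *Suppose that an injection $h:W_{T'}\to W_T$ sends marker lines to marker lines. Then $T'=T$, and $h$ fixes every $u_s$ and $v_s$.*

*Proof.* The induced injection of incidence graphs maps the unique cycle onto the unique cycle. So $\ell(T')=\ell(T)$ and $T'=T$. Now $h$ permutes the marker lines, the points $u_s$, and the points $v_s$. It fixes $u_0$, the only point on three marker lines. It fixes $v_0$, the only $v_s$ on two marker lines. Going round the cycle, it fixes every $u_s$ and $v_s$. ∎

An *occurrence* of $\Gamma_T$ in a hypergraph $A$ satisfying (C0) is a map $h:\Gamma_T\to A$ that sends each line onto a line. It need not be injective, but it is injective on the core. Its image lies in a single sort. Since a line with two points in a closed set lies in that set,
$$\text{if }B\le A\text{ and }h(W_T)\subseteq B,\text{ then }h(\Gamma_T)\subseteq B.\tag{4}$$

Let $\mathcal K_x$ consist of those $A\in\mathcal C(\Lambda,c_x)$ that satisfy the following requirement.

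* **(C3)** For every condition $T$ and every occurrence $h$ of $\Gamma_T$ in $A$, with image in sort $\lambda$, the isomorphism type of $\big(\lambda^{-1}\operatorname{cl}(h\bar z),\,h\bar z\big)$ belongs to $T$.

**Lemma 5.2.** *The class $\mathcal K_x$ is admissible, and $\lambda\mathcal K_x=\mathcal K_{\lambda x}$ for all $\lambda\in\Lambda$.*

*Proof.* Requirement (C3) passes to closed subsets, because closures do not change. A single edge contains no occurrences.

Consider an occurrence in a free amalgam of two members of $\mathcal K_x$. The image of the core consists of pairwise collinear points, so it lies in one factor. That factor is closed. By (4) it contains the whole occurrence, and so (C3) holds.

Finally, $\lambda\mathcal C(\Lambda,c_x)=\mathcal C(\Lambda,c_{\lambda x})$, and (C3) is invariant under left translation of sorts. ∎

The main point is that a gadget can be attached wherever (C3) permits it.

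**Lemma 5.3.** *Let $B\in\mathcal K_x$, and let $\bar b$ be a tuple in $B$ such that the type of $(\operatorname{cl}\bar b,\bar b)$ belongs to $T$. Form $B^+$ by attaching a copy of $\Gamma_T$ in sort $1$, identifying $z_t$ with $b_t$ and keeping all other points new. Then $B\le B^+$ and $B^+\in\mathcal K_x$.*

*Proof.* Write $W=W_T$. For $X\subseteq B^+$ put $X_0=X\cap B$ and $Y=X\cap W$. Let $m$ be the number of marker and terminal lines contained in $X$. Let $f$ be the number of private points in $X$ whose private line is not contained in $X$. Then
$$k:=\delta(X)-\delta(X_0)=|Y|-m+f.\tag{5}$$

*Step 1: $B$ is closed.* Distribute one unit of weight from each marker or terminal line among its core points, as follows.

* The line $\{u_s,v_s,u_{s+1}\}$ gives $1/3$ to each of its points.
* The other two marker lines give $1/2$ to each of $p,p'$ and to each of $q,q'$, respectively.
* A terminal line gives $1/2$ to each of its two core points.

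No point receives more than $5/6$. Hence $m\le5|Y|/6$, and
$$k\ge|Y|/6+f.\tag{6}$$
If $X\not\subseteq B$, then $Y\ne\varnothing$ or $f>0$, so the integer $k$ is at least $1$. Thus $B\le B^+$.

*Step 2: (C2) holds.* Suppose $X\not\subseteq B$. By (6),
$$|X\setminus B|\le|Y|+f+\binom{|Y|}2\le6k+\binom{6k}2\le21k^2.$$
Since $\delta(X_0)\ge0$ and $1+21k^2\le22^k$, we get
$$|X|\le22^{\delta(X_0)}(1+21k^2)\le22^{\delta(X)}.$$

*Step 3: (C0) and (C1) hold.* Condition (C0) is clear, and no edge properly contains another. The empty set and the points and edges of $B$ remain closed by Step 1. To see that the new points and lines are closed, it suffices to prove the following.

> If $X\not\subseteq B$ and $\delta(X)\le2$, then $|X|\le2$ or $X$ is a line.

For such an $X$, Step 1 gives $\delta(X_0)\le1$. Hence $|X_0|\le1$, by (C1) in $B$. The $b_t$ are distinct, so $X$ contains at most one terminal line. With $X'=X_0\cup Y$, equation (5) becomes
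$$\delta(X)=|X'|-m+f.\tag{7}$$

If $m\ge2$, then the $m$ lines counted in (7) cover at least $m+3$ points of $X'$:

* Two of these lines share at most one point. So two of them cover at least $5$ points, and three cover at least $6$.
* If $m=4$, at least three are marker lines. Three marker lines cannot form a triangle, so they cover at least $7$ points.
* Any $n$ marker lines cover at least $2n$ points, because the marker lines contain the respective disjoint pairs $\{u_s,v_s\}$, $\{p,p'\}$, $\{q,q'\}$. For $m\ge5$ this gives at least $2(m-1)\ge m+3$ points.

By (7) this would force $\delta(X)\ge3$. So $m\le1$.

If $m=1$, then (7) shows that $X'$ is a marker or terminal line and $f=0$. No pair in $X'$ has a private point, so $X=X'$.

If $m=0$, then $|X'|+f\le2$. Either $X$ contains a private line and is equal to it, or $|X|=|X'|+f\le2$.

*Step 4: (C3) holds.* Let $h$ be an occurrence of some $\Gamma_{T'}$ in $B^+$. If $h(W_{T'})\subseteq B$, use (4) and the fact that $B\in\mathcal K_x$.

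Otherwise $h(W_{T'})$ is a set of at least $12$ pairwise collinear points that is not contained in $B$. It contains no private point, since a private point is collinear with only two other points. So it meets $W$. A point of $W$ is collinear with at most one point of $B$, and a point of $B$ is collinear with at most two points of $W$. If $h(W_{T'})$ also met $B$, it would therefore have at most three elements. Hence $h(W_{T'})\subseteq W$.

The only lines inside $W$ are marker lines. By Lemma 5.1, $T'=T$ and $h$ fixes every $v_s$. The only line through $v_{2t-1}$ and $v_{2t}$ is their terminal line, so $h\bar z=\bar b$. By Step 1, the closure of $\bar b$ in $B^+$ equals its closure in $B$. Thus (C3) holds for $h$, by the hypothesis on $\bar b$. ∎

Let $M(x)$ be the generic hypergraph of $\mathcal K_x$, and let $G(x)$ be its automorphism group. Let $\mathbb A_x=(S;R)$ be the partial Steiner triple system formed by the points and lines of sort $1$.

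**Proposition 5.4.** *Every $G(x)$-invariant relation on $S$ is pp-definable in $\mathbb A_x$. Consequently, restriction gives $G(x)\cong\operatorname{Aut}(\mathbb A_x)$, the structure $\mathbb A_x$ is ω-categorical, and all its first-order definable relations are pp-definable.*

*Proof.* Empty relations are defined using $R(z,z,z)$.

Let $Q\subseteq S^r$ be a nonempty invariant set of injective tuples. By Proposition 2.3, the types of $(\operatorname{cl}\bar b,\bar b)$ for $\bar b\in Q$ form a finite set, hence a condition $T$. By homogeneity, $\bar b\in Q$ if and only if this type belongs to $T$. It follows that
$$\bar b\in Q\iff\text{there is an occurrence }h\text{ of }\Gamma_T\text{ in }S\text{ with }h\bar z=\bar b.$$
The forward implication follows from Lemma 5.3, applied to $B=\operatorname{cl}\bar b$, and the extension property. The reverse implication is (C3), applied to a closed set containing the image of $h$. The right-hand side is a pp-formula in $R$.

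Now let $P\subseteq S^r$ be any invariant relation. Let $Q$ be the set of injective tuples $(y_1,y_1',\dots,y_r,y_r')$ for which some $\bar a\in P$ satisfies $R(a_t,y_t,y_t')$ for all $t$. Then $Q$ is invariant, and therefore pp-definable. Moreover,
$$P(\bar a)\iff\exists\bar y\,\bar y'\,\Big(Q(y_1,y_1',\dots,y_r,y_r')\wedge\bigwedge_tR(a_t,y_t,y_t')\Big).$$
For the forward implication, every point lies on a line, and hence on infinitely many lines by Lemma 3.1(d). Two lines through a point have no other common point, so the $y_t,y_t'$ can all be chosen distinct. For the reverse implication, $y_t$ and $y_t'$ determine $a_t$.

Thus $\operatorname{Aut}(\mathbb A_x)$ preserves every $G(x)$-orbit on tuples from $S$. The restriction of $G(x)$ to $S$ is closed by Proposition 2.3, so it equals $\operatorname{Aut}(\mathbb A_x)$. The remaining assertions follow from Proposition 2.3. ∎

## 6. Proofs of Theorem B(2) and the lower bound in Theorem A

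**Proof of Theorem B(2).** Given a countable group $\Lambda$, take $x=0$. By (3), $\operatorname{Aut}(\Lambda,c_0)$ is $\Lambda$ in its regular action, so it is discrete. It preserves $\mathcal K_0$ by Lemma 5.2. Theorem 3.4(c) and Proposition 5.4 give $\operatorname{Out}(\operatorname{Aut}(\mathbb A_0))\cong\Lambda$.

For completeness we prove the known converse. Let $G=\operatorname{Aut}(\mathbb A)$, where $\mathbb A$ is ω-categorical. Replacing functions by their graphs, assume that $\mathbb A$ has only relations, of arity at most $k$, where $k\geq1$. Choose a finite set $F$ such that $F^k$ meets every orbit on $k$-tuples.

Suppose that $\Phi\in\operatorname{Aut}(G)$ preserves each set $\{g:ga=a'\}$ with $a,a'\in F$. Then $\pi(ga)=\Phi(g)a$, for $a\in F$ and $g\in G$, is a well-defined permutation that induces $\Phi$. It preserves every orbit on $k$-tuples, so $\pi\in G$. Hence $\operatorname{Inn}(G)$ is open. The Polish group $\operatorname{Out}(G)$ is therefore discrete and countable. ∎

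**Lemma 6.1.** *The relations $\cong_{\rm Aut}$, $\cong_{\rm End}$ and $\cong_{\rm Pol}$ agree on ω-categorical structures in which every first-order definable relation is pp-definable.*

*Proof.* An isomorphism of polymorphism clones restricts to one of their unary parts. An isomorphism of endomorphism monoids restricts to one of their groups of units. If the automorphism groups are isomorphic, the structures are bi-interpretable by [AZ]. By the hypothesis, they are then pp-bi-interpretable. So their clones are isomorphic by [BP]. ∎

**The lower bound in Theorem A.** Take $\Lambda=F_2$. If $y=\lambda x$, then $G(x)\cong G(y)$ by Lemma 5.2 and Theorem 3.4(b). If $G(x)\cong G(y)$, then $x\,E_\infty\,y$ by Theorem 3.4(a) and (3). By Proposition 5.4 and Lemma 6.1, the map $x\mapsto\mathbb A_x$ therefore reduces $E_\infty$ to each of the three relations. The further properties of $\mathbb A_x$ follow from Propositions 2.3, 3.3 and 5.4.

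It remains to check continuity. Whether a given finite sorted hypergraph belongs to $\mathcal K_x$ depends only on the values of $x$ at the sorts occurring in it. Use one fixed list of pairs, for all $x$, in the construction of the generic hypergraph in Section 2. Each stage then depends on finitely many values of $x$. Number the points of sort $1$ in their order of appearance. Later stages add no edges among existing points, so the resulting map $2^{F_2}\to\mathcal X$ is continuous. ∎

This also proves the lower bound in the Effros space of closed subgroups used in [KNT, NST]. The map $\mathbb A\mapsto\operatorname{Aut}(\mathbb A)$ is Borel on $\mathcal X$, because some automorphism sends $\bar a$ to $\bar b$ exactly when the two tuples have the same first-order type.

## 7. The upper bound in Theorem A

### Reduction to clones

By Lemma 6.1, expanding a structure by all its first-order definable relations is a Borel reduction of $\cong_{\rm Aut}$ to $\cong_{\rm Pol}$.

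For monoids, form $\mathbb A'$ from $\mathbb A$ by adding a new point $*$, unary predicates for $\{*\}$ and its complement, and the relation
$$\{(a,b,a',b'):a=b\text{ or }a'=b'\}.$$
Then $\mathbb A'$ is ω-categorical, and $\operatorname{End}(\mathbb A')\cong\operatorname{End}(\mathbb A)$.

An operation preserves the displayed relation if and only if it depends on at most one argument (see [Bo, §6.1]). So the $k$-ary polymorphisms of $\mathbb A'$ are the maps $\bar a\mapsto e(a_i)$, where $e\in\operatorname{End}(\mathbb A')$ and $1\le i\le k$. The index $i$ is determined by the values of the map on $\{0,*\}^k$.

Hence the $k$-ary part of $\operatorname{Pol}(\mathbb A')$ is the space $\operatorname{End}(\mathbb A)\times\{1,\dots,k\}$, and composition is given by
$$(e,i)\circ\big((e_1,j_1),\dots,(e_k,j_k)\big)=(ee_i,j_i).$$
Thus $\operatorname{End}(\mathbb A)\cong\operatorname{End}(\mathbb B)$ if and only if $\operatorname{Pol}(\mathbb A')\cong\operatorname{Pol}(\mathbb B')$. It remains to reduce $\cong_{\rm Pol}$ to $E_\infty$.

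### A smooth refinement

We allow the false formula as a pp-formula. Two structures are *pp-bi-definable* if some bijection carries the pp-definable relations of one onto those of the other. The next lemma is due to Feller and Pinsker [FP, Theorem 7]. We include a short proof.

**Lemma 7.1.** *There is a Borel map $\theta:\mathcal X\to\omega^\omega$ such that $\theta(\mathbb A)=\theta(\mathbb B)$ if and only if $\mathbb A$ and $\mathbb B$ are pp-bi-definable.*

*Proof.* For each $n$, consider the following finite object:

* the sets of orbits on $m$-tuples, for $m\le n$;
* the maps between these sets induced by all coordinate maps $\{1,\dots,m'\}\to\{1,\dots,m\}$;
* for each $m$, the family of sets of orbits whose union is pp-definable.

Let $\theta(\mathbb A)(n)$ code its isomorphism type. This is Borel, because orbits are first-order types. It is invariant under pp-bi-definability.

If $\theta(\mathbb A)=\theta(\mathbb B)$, König's lemma gives a compatible sequence of isomorphisms between the finite objects. The pairs of tuples lying in corresponding orbits form a back-and-forth system. This system respects equality, since $a=a'$ exactly when $(a,a')$ and $(a,a)$ lie in the same orbit. The resulting bijection witnesses pp-bi-definability. ∎

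**Lemma 7.2.** *The relation $\cong_{\rm Pol}$ is Borel, and $\theta$ takes countably many values on each of its classes.*

*Proof.* A *code* $\kappa$ consists of an integer $n$ and two pp-formulas, with $n$ and $2n$ free variables. Suppose that in $\mathbb A$ they define a set $D$ of $n$-tuples and an equivalence relation on $D$ with infinitely many classes. Let $\mathbb A^\kappa$ be the quotient, equipped with all relations whose preimages are pp-definable in $\mathbb A$. Index these relations by pp-formulas, and number the classes according to a fixed enumeration of $\omega^n$. This makes $\mathbb A\mapsto\mathbb A^\kappa$ a Borel map, defined on a Borel subset of $\mathcal X$.

Call $\kappa$ *good for $\mathbb A$* if the quotient map is one half of a pp-bi-interpretation between $\mathbb A$ and $\mathbb A^\kappa$. This is a Borel condition on $\mathbb A$. Indeed, the other coordinate map is determined by the single pp-formula that defines the graph of the composite coordinate map in $\mathbb A$. Given this formula, the requirements for a pp-bi-interpretation quantify only over formulas and finite tuples.

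We claim that
$$\mathbb A\cong_{\rm Pol}\mathbb B\iff\theta(\mathbb B)=\theta(\mathbb A^\kappa)\text{ for some code }\kappa\text{ that is good for }\mathbb A.\tag{8}$$
The reverse implication follows from [BP] and Lemma 7.1.

For the forward implication, [BP] gives a pp-bi-interpretation. Let $\kappa$ define the domain and kernel of its coordinate map onto $\mathbb B$. A relation on $\mathbb B$ is pp-definable if and only if its preimage in $\mathbb A$ is pp-definable. One direction holds for every pp-interpretation. For the other, pull the preimage back to $\mathbb B$ and use the pp-definable graph of the composite coordinate map. Hence the induced bijection $\mathbb A^\kappa\to\mathbb B$ witnesses pp-bi-definability, and $\kappa$ is good.

There are countably many codes, so (8) proves the lemma. ∎

### Conclusion of the proof

We use the first reflection theorem [Ke, 35.10] in the following form. Let $\Psi$ be a property of subsets of a Polish space, such that $\{w:\Psi(Z_w)\}$ is coanalytic whenever the $Z_w$ are the sections of an analytic set. Then every analytic set with property $\Psi$ is contained in a Borel set with property $\Psi$.

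By Lemma 7.2, the sets
$$P=\{(\theta\mathbb A,\theta\mathbb B):\mathbb A\cong_{\rm Pol}\mathbb B\},\qquad Q=\{(\theta\mathbb A,\theta\mathbb B):\mathbb A\not\cong_{\rm Pol}\mathbb B\}$$
are analytic. Equality of $\theta$-values implies $\cong_{\rm Pol}$. So $P$ is an equivalence relation on $\theta(\mathcal X)$ with countable classes, and $Q$ is disjoint from $P$ and from the diagonal.

For $Z\subseteq\omega^\omega\times\omega^\omega$, let $\Psi(Z)$ say that all horizontal and vertical sections of $Z$ are countable, and that the equivalence relation generated by $Z$ is disjoint from $Q$. This property satisfies the hypothesis of the reflection theorem. For the first clause this follows from the Mazurkiewicz–Sierpiński theorem, which says that the set of points at which an analytic set has uncountable section is analytic [Ke, 29.19]. Failure of the second clause is witnessed by a finite path, so it is an analytic condition.

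Since $\Psi(P)$ holds, there is a Borel set $Z\supseteq P$ with property $\Psi$. The equivalence relation $F$ generated by $Z$ has countable classes, and it is Borel by the Lusin–Novikov theorem [Ke, 18.10]. It contains $P$ and is disjoint from $Q$. Therefore $\theta$ is a Borel reduction of $\cong_{\rm Pol}$ to $F$.

Finally, $F$ is Borel reducible to $E_\infty$. Together with Section 6, this proves Theorem A. ∎

## References

[AZ] G. Ahlbrandt, M. Ziegler, *Quasi finitely axiomatizable totally categorical theories*, Ann. Pure Appl. Logic 30 (1986).

[B+] G. Barmpalias et al., *Open problems in mathematical logic*, arXiv:2608.26628.

[Bo] M. Bodirsky, *Complexity of Infinite-Domain Constraint Satisfaction*, Cambridge University Press, 2021.

[BP] M. Bodirsky, M. Pinsker, *Topological Birkhoff*, Trans. Amer. Math. Soc. 367 (2015).

[BS] M. Bodirsky, F. M. Schneider, *A topological characterisation of endomorphism monoids of countable structures*, Algebra Universalis 77 (2017).

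[Co] G. Conant, *An axiomatic approach to free amalgamation*, J. Symb. Log. 82 (2017).

[DJK] R. Dougherty, S. Jackson, A. S. Kechris, *The structure of hyperfinite Borel equivalence relations*, Trans. Amer. Math. Soc. 341 (1994).

[EHN] D. M. Evans, J. Hubička, J. Nešetřil, *Automorphism groups and Ramsey properties of sparse graphs*, Proc. Lond. Math. Soc. 119 (2019).

[FP] R. Feller, M. Pinsker, *Decidability of interpretability*, arXiv:2602.02302.

[Ho] W. Hodges, *Model Theory*, Cambridge University Press, 1993.

[Ke] A. S. Kechris, *Classical Descriptive Set Theory*, Springer, 1995.

[KNT] A. S. Kechris, A. Nies, K. Tent, *The complexity of topological group isomorphism*, J. Symb. Log. 83 (2018).

[MT] D. Macpherson, K. Tent, *Simplicity of some automorphism groups*, J. Algebra 342 (2011).

[Ni] A. Nies (ed.), *Logic Blog 2023–2024*, arXiv:2503.12673.

[NP] A. Nies, G. Paolini, *Oligomorphic groups, their automorphism groups, and the complexity of their isomorphism*, arXiv:2410.02248.

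[NST] A. Nies, P. Schlicht, K. Tent, *Coarse groups, and the isomorphism problem for oligomorphic groups*, J. Math. Log. 22 (2022); arXiv:1903.08436.

[Pa] G. Paolini, *The isomorphism problem for oligomorphic groups with weak elimination of imaginaries*, Bull. Lond. Math. Soc. 56 (2024).

[TV] S. Thomas, B. Veličković, *On the complexity of the isomorphism relation for finitely generated groups*, J. Algebra 217 (1999).
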